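\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\done}{\hfill$\square$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{ques}{Question}

\begin{document}

\title{Two-generator closed hyperbolic 3-manifolds and their Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed 3-manifold is two-generator if two elements generate its fundamental group. Manifolds of Heegaard genus two have this property, and it is an open question whether the converse holds for hyperbolic manifolds. We prove the converse for every closed orientable hyperbolic 3-manifold whose volume exceeds a universal constant. No bound on the injectivity radius is assumed. It follows that all counterexamples, if there are any, come from finitely many manifolds by Dehn filling.
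\end{abstract}

\maketitle

\section{Introduction}

A closed orientable 3-manifold is \emph{two-generator} if its fundamental group can be generated by two elements. Hyperbolic manifolds of this kind account for the exceptional cases in the rigidity theorem of Gabai, Meyerhoff and N.~Thurston \cite{gmt}. Champanerkar, Lewis, Lipyanskiy and Meltzer \cite{cllm} showed that a closed hyperbolic 3-manifold whose shortest geodesic has no tube of radius $\ln(3)/2$ is covered by one of six two-generator manifolds. They were studying a conjecture from \cite{gmt}, since corrected and completed by Gabai and Trnkov\'a \cite{gt}. One part of it says that these six manifolds have Heegaard splittings of genus two. Behind that part lies the first case of the rank versus genus problem for hyperbolic manifolds.

\begin{ques}\label{q}
Does every two-generator closed orientable hyperbolic 3-manifold have Heegaard genus two?
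\end{ques}

Boileau and Zieschang \cite{bz} found two-generator Seifert manifolds of genus three. Li \cite{li} found hyperbolic manifolds whose rank is less than their genus, but his examples leave Question~\ref{q} open. The closest positive result is an unpublished theorem of Agol (see \cite{bs,souto}): for each $\epsilon>0$, only finitely many counterexamples have injectivity radius at least $\epsilon$. Biringer and Souto \cite{bs} described the manifolds of any given rank under the same hypothesis. Zevenbergen \cite{zev} recently showed that rank equals genus for all but finitely many closed arithmetic manifolds of each rank.

In this paper we allow arbitrarily many, arbitrarily short geodesics. In Section~2 we use the Thurston norm to control how an immersed submanifold can overlap itself. In Section~3 we unwrap the manifold along closed geodesics and construct surfaces of bounded area that enclose large balls. Here we use the shrinkwrapping of Calegari and Gabai \cite{cg} in the form given by Soma \cite{soma}, and the harmonic sweepouts of Hass, Thompson and Thurston \cite{htt}. The idea of keeping some lifts of a geodesic and branching over the others also comes from \cite{soma}. In Section~4 we find an embedded handlebody of genus two that carries the fundamental group. Its complement need not be a handlebody. It can be a twisted $I$-bundle with solid tori attached, and in Section~5 we extend the handlebody across such bundles as an immersion. In Section~6 we show that this process must end in a splitting of genus two. The result is the following.

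\begin{thm}\label{main}
There is a constant $v_0$ such that every two-generator closed orientable hyperbolic 3-manifold of volume greater than $v_0$ has Heegaard genus two.
\end{thm}

Such manifolds exist with arbitrarily large volume \cite{schultens}.

\section{Separating surfaces and overlapping submanifolds}

Throughout, $M$ is a two-generator closed orientable hyperbolic 3-manifold, $\Gamma=\pi_1M$, and $\Sigma$ is the closed orientable surface of genus two. \emph{Handlebody} means handlebody of genus two. Subsurfaces of $\Sigma$ are essential. A connected subset of $M$ is \emph{elementary} if its fundamental group has cyclic or trivial image in $\Gamma$. A \emph{collar} of a subsurface $S\subset\partial D$ is an embedded $S\times I\subset D$ that meets $\partial D$ in $S=S\times0$. We use three standard facts.

\smallskip
\noindent(F1) An incompressible surface in $S\times I$ with non-empty boundary in $S\times1$ is parallel to a subsurface of $S\times1$ \cite{wald}. If we cut along a family of such surfaces, each piece is a product over the surface through which it is entered from $S\times0$.

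\smallskip
\noindent(F2) Let $A$ be compact and irreducible, and let $\Phi$ be a $\pi_1$-injective subsurface of a boundary component of genus two. Call the lifts of its components to the universal cover \emph{sheets}. If two distinct sheets have a non-cyclic common stabilizer, then $A$ contains an $I$-bundle $B$ with $\chi(B)=-1$ whose horizontal boundary $\partial_hB$ is a subsurface of $\Phi$ \cite{js}. We take $B$ maximal and call it the \emph{page} of $(A,\Phi)$. The two sheets lie on opposite sides of a lift of $B$, and their common stabilizer is the group of a component of $\partial_hB$.

The complement of $\partial_hB$ in the genus two surface consists of at most three annuli. The \emph{valence} of a solid torus component of $A\sm B$ is the total number of times the vertical annuli of $B$ wind around it. A component of valence one gives a compressing disc that misses the other components. One of valence two extends the $I$-bundle. If $A$ is a handlebody, all components are solid tori and one of them has valence one.

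\smallskip
\noindent(F3) A nontrivial null-homologous element of a free group of rank two lies in no proper free factor. So a curve representing it in a handlebody meets every essential disc at least twice. Likewise, a non-elementary subset of a handlebody in $M$ meets every essential disc.

\begin{lem}\label{tori}
{\rm(a)} A sphere or torus in $M$ bounds a solid torus or a submanifold contained in a 3-ball. In particular it does not separate two non-elementary sets.

{\rm(b)} Let $A\subset M$ be bounded by a surface of genus two that compresses in $A$. If $A$ and $M\sm A$ are non-elementary, then $A$ is a handlebody.
\end{lem}

\pf Part (a) holds because $M$ is irreducible and atoroidal. In (b), a compressing disc cuts $A$ into one or two pieces bounded by tori. By (a), each is a solid torus or has trivial image in $\Gamma$. The second possibility would make $A$ elementary. \done

It follows that if $M\sm A$ is non-elementary, the components of the complement of a page in $A$ are elementary. Suppose $D\subset M$ is a handlebody with non-elementary complement, and $E\subset D$ is a non-elementary set or a union of at least four distinct closed geodesics. Then
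\begin{equation}\label{nopage}
(D\sm E,\partial D)\ \text{ has no page.}
\end{equation}

In the next two lemmas $R$ and $R'$ are disjoint, compact, connected, non-elementary submanifolds of $M$. The \emph{linking number} of a 2-cycle in their complement that is null-homologous in $M$ is its intersection number with an arc from $R$ to $R'$.

\begin{lem}\label{norm}
Let $F$ be a closed oriented surface without sphere components, mapped to $M\sm(R\cup R')$ with linking number $d$. Then $-\chi(F)\ge2|d|$.
\end{lem}

\pf The singular and embedded Thurston norms agree \cite[Corollary 6.18]{gabai}. So $F$ is homologous in $M\sm(R\cup R')$ to an embedded surface of norm at most $-\chi(F)$. That surface bounds an integer-valued function on $M$, whose level sets divide it into at least $|d|$ surfaces separating $R$ from $R'$. By Lemma~\ref{tori}(a), each has a component of genus at least two. \done

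\begin{lem}\label{overlap}
Let $Y$ be a compact irreducible submanifold of the exterior of $R\cup R'$. Let $p:\tilde Y\to Y$ be a covering, and let $Q\subset\tilde Y$ be a compact submanifold with connected frontier $E$. Assume the following.
\begin{enumerate}
\item[(i)] $E$ is $\Sigma$ or a subsurface of it, and $p|E$ extends, by an embedding of $\Sigma\sm E$ in $\partial Y$, to a map of $\Sigma$ with linking number $\pm1$.
\item[(ii)] For some union $\mathcal T$ of torus components of $\partial Y$, the map $p$ is injective on $Q\cap p^{-1}(\partial Y\sm\mathcal T)$, and this set meets every component of $Q$.
\end{enumerate}
Then, after an isotopy of $Q$ fixing $\partial\tilde Y$, either $p$ embeds $Q$, or some loop in $Y$ has two distinct lifts to $E$, each a boundary curve of an essential singular annulus in $(Q,E)$.
\end{lem}

\pf A compression of $E$ would contradict Lemma~\ref{norm}, so $p|E$ is $\pi_1$-injective. Replace it by a map of least area in its homotopy class rel boundary. By \cite{fhs} (see \cite{jr} for the PL version), the lift to $\tilde Y$ is embedded and isotopic to $E$, and compact subsurfaces of covers of $E$ minimize area rel boundary. After the usual perturbation, the self-intersections are transverse and all double curves are essential.

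Suppose $p|Q$ is not injective, and let $J$ be a component of the compact 3-manifold
\[
\{(q_1,q_2)\in Q\times Q:\ q_1\ne q_2,\ p(q_1)=p(q_2)\}.
\]
Its boundary consists of tori over $\mathcal T$ and of the surfaces $E_1=J\cap(E\times Q)$ and $E_2=J\cap(Q\times E)$, which meet along double curves. These two surfaces are not both empty, for otherwise $J$ would cover a component of $Q$, contrary to (ii).

Each $E_i$ is a compact essential subsurface of a cover of $E$. By \cite{scott} it embeds in a possibly disconnected cover $\Sigma_i$ of $\Sigma$, of finite degree $d_i$. Glue $\Sigma_1\sm E_1$ to $\Sigma_2\sm E_2$ along the double curves. The result has no sphere components. Since $E_1\cup E_2$ is homologous to tori over $\mathcal T$, its linking number is $\pm(d_1+d_2)$. Lemma~\ref{norm} gives
\[
2(d_1+d_2)+\chi(E_1)+\chi(E_2)\ \ge\ 2(d_1+d_2).
\]
So $E_1$ and $E_2$ consist of annuli.

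Map an annulus of $E_1$ to $Q$ by the second projection. If it were homotopic rel boundary into $E$, then in the cover of $Y$ belonging to its core it would be parallel to an annulus in another lift of $E$. Exchanging the two and rounding corners would reduce area. So it is essential, and the same holds for $E_2$. Any double curve on $\partial J$ gives the required loop. \done

\section{Unwrapping along geodesics}

A quantity is \emph{bounded} if it has a bound independent of $M$. Let $M_{\ge\rho}$ be the set of points on no essential loop shorter than $\rho$. Fix a small Margulis constant $\epsilon_0$, and call the points of $M_{\ge\epsilon_0}$ \emph{thick}. Balls $B(x,r)$ are metric balls in $M$. They need not be simply connected, and we thicken them slightly when a submanifold is needed. We always assume that $\vol(M)$ is so large that no ball under discussion contains the thick part. As the thick part is connected, a large ball about a thick point then contains many thick points that are far apart.

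A point is \emph{good} if two loops of length at most $K_0$ based there generate a non-cyclic subgroup of $\Gamma$. The constant $K_0$ is chosen large enough for Lemmas~\ref{good} and~\ref{start}. An \emph{$r$-ball} is a ball of radius $r\ge K_0$ about a thick point in which every thick point is good. It is non-elementary.

We recall some facts about harmonic maps (see \cite{htt,lab}). Fix a homotopy class of maps of $\Sigma$, with non-abelian image, into a complete 3-manifold with hyperbolic cusps and pinched curvature at most $-\kappa<0$. Each conformal structure determines a unique harmonic map in the class. It varies continuously and has area at most $4\pi/\kappa$. A map of area $a$ has energy at most $a+1$ for some conformal structure. The geodesic homotopy from it to the harmonic map does not increase energy, so it passes through maps of area at most $a+1$. By comparison of Jacobi fields, the volume swept out by this homotopy is bounded in terms of $a$ and $\kappa$.

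\begin{lem}\label{good}
Let $f:C\to M$ be a $\pi_1$-surjective map of a handlebody such that $f|\partial C$ has area at most $20\pi$. If $y$ is thick, $f(\partial C)$ misses $B(y,K_0)$ and $f$ has nonzero degree at $y$, then $y$ is good.
\end{lem}

\pf If not, $B(y,K_0/2)$ is isometric to a ball about a thick point in the quotient of $\HH$ by a cyclic or trivial group. It then contains an embedded round ball $B_0$ whose radius tends to infinity with $K_0$. By the facts above, $f|\partial C$ is homotopic to its projection onto a spine of $C$ through maps of area at most $20\pi+1$. Since $\Gamma$ has trivial centre, the homotopy is unique up to homotopy rel ends, so it has nonzero degree on $B_0$. At some time the points swept with nonzero degree fill half of $B_0$. The relative isoperimetric inequality now bounds the radius of $B_0$. \done

Pairs of isometries of $\HH$ that move a base point by at most $K_0$ and generate a torsion-free non-elementary discrete group form a compact set \cite{jk}. So, given the two loops at a good point $x$, some word of bounded length in their commutator subgroup has its axis within bounded distance of $x$. Call the resulting closed geodesic $\delta(x)$ the \emph{obstacle} at $x$. It has bounded length, and it is rationally null-homologous in a ball of bounded radius about $x$.

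Fix $\eta>0$ so small that all obstacles are at distance more than $10$ from $M\sm M_{\ge\eta}$, and that the $20$-neighbourhood of $M\sm M_{\ge\eta}$ has at most a tenth of the volume of $M\sm M_{\ge\epsilon_0}$. From now on \emph{tube} means component of $M\sm M_{\ge\eta}$.

\begin{lem}\label{start}
There are a good point $x$, a bounded $K_1$, and a $\pi_1$-surjective map of a graph $X$ of rank two into the union of $B(x,K_1)$ and the tubes. Within this union, the two loops at $x$ are homotopic into $X$.
\end{lem}

\pf We apply the generalized Nielsen reduction of Kapovich and Weidmann \cite[Theorem 2.4]{kw} at most three times. Since $\Gamma$ is not free, it yields generators $a,b$ with $a$ of bounded translation length, and a point $\tilde x\in\HH$ moved a bounded distance by nontrivial powers of both $a$ and $a'$, where $a'=b$ or $a'=bab^{-1}$. Let $x$ be its image. Slide the two loops at $x$ along the perpendiculars to the axes. Their lengths decay exponentially, so within a bounded distance each reaches its axis or enters a tube. The perpendiculars and the two closed geodesics carry both $a$ and $b$. \done

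Let $\delta$ be a finite union of closed geodesics at distance more than $10$ from the tubes. As in \cite[\S5]{canary}, a small change of metric near $\delta$ makes it a geodesic link with a thin hyperbolic tubular neighbourhood $\nu(\delta)$, keeping the curvature below $-1/2$. The complement $M\sm\delta$ then has a complete metric of pinched negative curvature, with hyperbolic cusps, that is unchanged outside $\nu(\delta)$ (see \cite{agoldrill}). In particular $M\sm\delta$ is hyperbolizable, so its covers with finitely generated group are tame \cite{agoltame,cg}. If $\delta$ consists of obstacles at far apart points, then by compactness the radius of $\nu(\delta)$ can be bounded below, and the curvature is at most a universal $-\kappa<0$.

We use Soma's theorem \cite[Theorem 0.1]{soma} in the following form; as noted there, it holds for such metrics. Let $\Delta$ be a geodesic link, and let $\Sigma$ be an embedded surface missing $\Delta$ whose compressing discs all meet $\Delta$ at least twice. Then $\Sigma$ can be homotoped, missing $\Delta$ until the last instant, to a piecewise ruled surface with cone angles at least $2\pi$. We call this a \emph{wrapping}. Its curvature is at most the ambient upper bound at each point.

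An \emph{unwrapping along $\delta$} is a $\pi_1$-surjective local homeomorphism $p:N\to M$ such that $N$ is the interior of a handlebody, $p^{-1}(\delta)$ is compact, and $p$ is a covering over $M\sm\delta$. We also require that some obstacle be covered by a closed curve $\gamma_0$ that is null-homologous in $N$. The components of $p^{-1}(\nu(\delta))$ that miss $p^{-1}(\delta)$ are the \emph{cusps} of $N$. We pull back the metric of $M\sm\delta$ on the cusps and that of $M$ elsewhere. This makes $N$ complete.

\begin{prop}\label{enclose}
Every unwrapping contains a handlebody $C\supset p^{-1}(\delta)$, with product complement, that has the following properties.
\begin{enumerate}
\item[(a)] For each $\rho>0$, the part of $p(\partial C)\cap M_{\ge\rho}$ at distance more than $3$ from $\delta$ is covered by a number of unit balls that depends only on $\rho$.
\item[(b)] $C$ contains a path from $\gamma_0$ to a cusp of $N$ whose image misses the tubes.
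\item[(c)] Every thick point of $p(C)$ at distance more than $K_0+1$ from $p(\partial C)\cup\delta$ is good.
\end{enumerate}
\end{prop}

\pf The kernel of $p_*$ is a nontrivial normal subgroup, so it contains the class of a closed geodesic $\gamma$. This geodesic enters a cusp, since otherwise it would project to a null-homotopic closed geodesic. Perturb the metric so that $\Delta=\gamma_0\cup\gamma\cup p^{-1}(\delta)$ is a link. By (F3), a level surface far out in the end has a wrapping $F$. By Gauss--Bonnet, the area of $F$ outside $p^{-1}(\nu(\delta))$ is at most $8\pi$.

Push $F$ off $\Delta$. It is then homotopic in $N\sm\Delta$ to an embedding in any given neighbourhood of its image. As in \cite{bonahon}, this embedding is the surface of least area \cite{fhs} for a metric that is enlarged away from $F$. If we first shrink the metric over $\nu(\delta)$, it has area at most $9\pi$ outside $p^{-1}(\nu(\delta))$. It is isotopic to the level surface in $N\sm\Delta$, and we let $C$ be the handlebody that it bounds.

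(a) Assume $\rho<1$. Let $z\in F$ project to a point of $M_{\ge\rho}$ at distance more than $2$ from $\delta\cup p(\gamma_0)$. A loop at $z$ shorter than $\rho$ is null-homotopic in $N\sm\gamma_0$, hence in $F$. So the disc of radius $\rho/2$ about $z$ in $F$ has area at least $\pi\rho^2/4$. This bounds the number of separated points of this kind. Since $p(\gamma_0)$ has bounded diameter and $\partial C$ is close to $F$, part (a) follows.

(c) Compose $p|C$ with a map of $M$ that collapses $\nu(\delta)$ radially to $\delta$ and at most doubles areas. Now apply Lemma~\ref{good}.

(b) Cut $C$ along the preimage of the boundaries of the tubes, and let $\pi_1N$ act on the dual tree. Each edge lies on a lifted tube in the universal cover of $N$. Lifted tubes are convex, their stabilizers are cyclic or trivial, and nontrivial elements stabilizing different ones do not commute. The element $\gamma_0$ is elliptic, so by (F3) every edge of the minimal subtree has nontrivial stabilizer. Since $\chi(\pi_1N)=-1$, exactly one orbit of vertices has non-cyclic stabilizer.

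It is therefore enough to prove the following. Let $\ell$ be a lift of $\gamma_0$ or $\gamma$, and let $v$ be the vertex containing a point of $\ell$ outside the lifted tubes. Then the stabilizer of $v$ is not cyclic. By convexity $\ell$ visits each lifted tube at most once. So after deleting the visits that enter and leave by the same edge, it traces either the single vertex $v$ or a line through $v$. A line lies in the minimal subtree, and its two edges at $v$ belong to different lifted tubes. This proves the claim in that case. In the other case the stabilizer of $\ell$ fixes $v$ and no edge, because $\ell$ is not the axis of a tube. So $v$ lies in the minimal subtree. It is then a global fixed point, or it has an edge whose stabilizer does not commute with that of $\ell$. \done

We note two consequences.

\smallskip
\noindent(C1) Given $r$ and $s$, there is $r^*$ with the following property. Suppose the path in (b) passes over a point $z$ and leaves $B(z,r^*/2)$, and that $\delta\cap B(z,r^*)$ lies in $s$ given balls of radius $r$. Then there is an $r$-ball $R\subset B(z,r^*)$, at distance more than $1$ from $p(\partial C)$ and the given balls, such that a component $\tilde R$ of $p^{-1}(R)$ lies in $C$. This component is joined to the given point of the path within $p^{-1}(B(z,r^*))$. Indeed, by (a) the path has a point far from $p(\partial C)$ and the given balls before it leaves $B(z,r^*/2)$. There is a thick point within bounded distance of that point, and (c) applies.

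\smallskip
\noindent(C2) Suppose $\delta$ consists of obstacles at some of the centres of a family of far apart $r$-balls. By (a) and the connectedness of $\partial C$, at most $k=k(r)$ of these balls meet $p(\partial C)$.

\begin{lem}\label{pants}
There is a constant $r_0$ with the following property. Let $\delta$ consist of obstacles at far apart points, and let $Y\cong\Sigma\times\RR$ be a cover of $M\sm\delta$. Suppose an $r_0$-ball $R$ misses $\nu(\delta)$ and lifts homeomorphically to $Y$. Then the image of $\pi_1R$ in $\pi_1\Sigma$ is not conjugate into the group of a pair of pants in $\Sigma$.
\end{lem}

\pf Suppose it lies in $\pi_1P$ for a pair of pants $P$. Identify $R$ with its lift. Choose thick points $y_1,\dots,y_n$ in $R$, far from each other and from $\partial R$. We can take $n$ large if $r_0$ is large.

Let $h:\Sigma\to Y$ be a harmonic homotopy equivalence with $h(z)$ within $\epsilon_0/4$ of some $y_j$. Add a small multiple of the hyperbolic metric of the domain to the metric induced by $h$. The result has bounded area. It is nonpositively curved, being induced by the harmonic graph of $h$. Its injectivity radius at $z$ is bounded below. If a disc of radius $t$ about $z$ has cyclic or trivial image in $\pi_1\Sigma$, then by convexity of displacement it contains a radius along which the injectivity radius stays bounded below. Its area is then at least a constant times $t$.

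So some metric disc about $z$, of bounded radius and bounded perimeter, has non-cyclic image. It maps into $R$, so after its trivial holes are filled it is isotopic to $P$. Thus a standard triple of boundary generators of $\pi_1P$ is represented by loops of bounded length at $y_j$. Up to conjugacy there are two such triples, and their images in $\Gamma$ do not commute. By the Margulis lemma, the points of $\HH$ moved a bounded distance by such a triple form a set of bounded diameter. Hence, for all but two indices $j$, every harmonic map in the class misses $B(y_j,\epsilon_0/4)$.

Now wrap a high level surface and a low level surface around the union of the obstacles $\delta(y_j)$. As in Proposition~\ref{enclose}(a), these wrappings $F^\pm$ come near only boundedly many $y_j$. For the other indices, a homotopy from $F^-$ to $F^+$ has degree $\pm1$ on $B(y_j,\epsilon_0/4)$. One such homotopy consists of two geodesic homotopies of bounded volume and a path of harmonic maps. This bounds $n$, a contradiction. \done

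We take $r_0$ so large that $B(x,r_0)$ contains $\delta(x)$ and the rational null-homology of it.

\section{A handlebody that carries the fundamental group}

\begin{thm}\label{handlebody}
For every $r$, if $\vol(M)$ is large enough, then $M$ contains a $\pi_1$-surjective handlebody $V$ such that $V$ contains an $r$-ball and $M\sm V$ is non-elementary.
\end{thm}

\pf Let $x$ and $X$ be given by Lemma~\ref{start}. If $\delta$ is far from $x$ and the tubes, then $X$ defines a subgroup $H_0<\pi_1(M\sm\delta)$ that surjects onto $\Gamma$. In any cover whose group contains $H_0$, the obstacle $\delta(x)$ provides a null-homologous curve $\gamma_0$.

\medskip
\emph{Step 1: $M$ contains $r_1$-balls, with $r_1$ as large as we like.}
We first show that if the $20$-neighbourhood of a set $E$ has at most a fifth of the volume of $M$, then some closed geodesic is at distance more than $10$ from $E$. Let $U$ be the complement of the open $20$-neighbourhood. Let $\mathcal A$ be the operator on $L^2(M)$ that averages over the endpoints of geodesic segments of length between $10$ and $11$. It is symmetric and compact. The functional
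\[
\langle\mathcal A\phi,\phi\rangle-\tfrac12\textstyle\int\phi,\qquad 0\le\phi\le1_U,
\]
is at least $\vol(M)/10$ at $1_U$, and it attains its maximum. At a maximizer, the continuous function $\mathcal A\phi$ is at least $1/4$ on the support of $\phi$. So from every point of the support, a quarter of the directions lead back to it by such a segment. A spherical cap of radius $\pi/4$ contains less than a quarter of the directions. Hence there is an infinite broken geodesic with vertices in $U$, edges of length between $10$ and $11$, and angles at least $\pi/4$. It stays within distance $2$ of a geodesic ray, and the closing lemma gives the closed geodesic.

Apply this three times. Each time take for $E$ the tubes, a large ball about $x$, and one point on each geodesic already found. Let $\delta$ be the union of the three geodesics. Since $b_1(M\sm\delta)\ge3$, the group $H_0$ has infinite index. A non-abelian two-generator subgroup of infinite index is free \cite[Theorem VI.4.1]{js}, so by tameness the corresponding cover is an unwrapping. Now (C1), with $z$ near $x$, gives an $r_1$-ball.

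\medskip
\emph{Step 2: choice of a subgroup.}
Assume $r\ge r_0$ and put $s=k(r)+4$. By Step 1 there are $r$-balls $R_1,\dots,R_s$ far from each other and from $x$. Now let $\delta=\delta_1\cup\dots\cup\delta_s$ consist of the obstacles at their centres, and put $G=\pi_1(M\sm\delta)$.

For each $i$ there is a class in $H^1(M\sm\delta;\ZZ)$, supported in $R_i$, that is nonzero on the meridian of $\delta_i$. Choose a prime $\ell$ dividing none of these values, and fill the cusps along long slopes on which the classes vanish mod $\ell$. We obtain a closed hyperbolic manifold $M'$ with $\dim H_1(M';\ZZ/\ell)\ge4$, in which the image of $H_0$ is not cyclic. By \cite[Proposition 1.1]{sw}, all two-generator subgroups of $\pi_1M'$ have infinite index, so they are free.

Let $\mathcal H$ be the family of subgroups $H\supset H_0$ of $G$ generated by two maximal abelian subgroups $A_1,A_2$. The image $\bar H$ in $\pi_1M'$ is the free product of the cyclic images of the $A_i$. So $H$ has infinite index, and the $A_i$ are not conjugate in $H$. Let $t$ be the number of $A_i$ of rank two. A compact core for $H$ has at least $t$ boundary tori and a boundary component of higher genus. Since $b_1(H)\le2+t$, its boundary consists of exactly these tori and a surface of genus two.

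Any Dehn filling of these tori has a two-generator group of deficiency two, which is therefore free on those generators. Every nontrivial element of $A_1*A_2$ survives in some such quotient, so $H=A_1*A_2$. Filling along the meridians of $\delta$ turns the cover belonging to $H$ into an unwrapping $p:N\to M$, in which $p^{-1}(\delta)$ has $t\le2$ components.

Ascending chains of free subgroups of constant rank in $\pi_1M'$ terminate \cite[Theorem 1.1]{bl}. Choose $H\in\mathcal H$ with $\bar H$ maximal and, subject to that, with $t$ maximal. We claim that
\begin{equation}\label{maximal}
\parbox{0.8\textwidth}{in any nontrivial decomposition $H=A_1'*A_2'$, the factors are maximal abelian in $G$ and are not conjugate in $G$.}
\end{equation}
The factors are abelian, and those of rank two are conjugate to the $A_i$. Enlarging both to maximal abelian subgroups changes neither $\bar H$ nor $t$. So a cyclic factor stays cyclic. It does not grow, because adjoining a root would enlarge $\bar H$. If $A_2'=gA_1'g^{-1}$, then $A_1'$ and the maximal abelian subgroup containing $g$ would generate a member of $\mathcal H$ with larger image. This proves \eqref{maximal}.

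\medskip
\emph{Step 3: embedding.}
Let $C\subset N$ be given by Proposition~\ref{enclose}. By (C1) it contains a component $\tilde R$ of the preimage of an $r$-ball $R$ that misses the $R_i$. By (C2), some $R'=R_i$ misses $p(\partial C)$ and has $p^{-1}(\delta_i)=\emptyset$. All components of $p^{-1}(R')$ are non-compact, so they miss $C$. By Lemma~\ref{norm}, $C$ has degree one over $R$. Shrink $\nu(\delta)$ so that $C$ misses the cusps, and put $C^\circ=C\sm p^{-1}(\nu(\delta))$ and $Q=C^\circ\sm\tilde R$. Thus $\pi_1C^\circ=H$.

We may assume that every essential embedded annulus in $(Q,\partial C)$ is incompressible in $C^\circ$. Suppose one compresses, and cut $C^\circ$ along it. The compressing disc meets $\tilde R$, so it lies in the piece $C_0^\circ$ containing $\tilde R$. If the annulus did not separate, $H$ would be the free product of $\ZZ$ and a non-abelian quotient of $\pi_1C_0^\circ$, which is impossible. So it separates, and $\pi_1C_0^\circ$ is a non-abelian free factor of $H$, hence all of $H$. The other piece contains no component of $p^{-1}(\delta)$, and removing it leaves a handlebody with the same properties. This process stops by Haken finiteness, because the successive boundaries are incompressible in $Q$ by Lemma~\ref{norm}.

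The pair $(Q,\partial C)$ has no page, since $\tilde R$ has non-cyclic image in $\pi_1C$ and so lies in no submanifold of $C$ bounded by tori. By \cite{js}, the boundary curves of essential singular annuli in $(Q,\partial C)$ are therefore powers of the cores of the frontier annuli of the characteristic submanifold. These disjoint annuli are incompressible in $C^\circ$. They are not parallel to the boundary there, because a solid torus cannot contain $\tilde R$.

As $H$ is a free product, $C^\circ$ has an essential disc. We can choose it disjoint from all the frontier annuli: otherwise an outermost arc of intersection gives a boundary compression of one annulus, and the result is such a disc. The disc gives a decomposition $H=A_1'*A_2'$ in which all these cores are nontrivial and conjugate into the factors.

Apply Lemma~\ref{overlap} with $Y=M\sm(\nu(\delta)\cup R\cup R')$. In the second alternative of that lemma, some $g\in G\sm H$ conjugates a nontrivial element of a factor into a factor. Maximal abelian subgroups of $G$ are malnormal, and distinct ones meet trivially, so this contradicts \eqref{maximal}. Hence $p$ embeds $Q$, and with it $C$. Take $V=p(C)$. Its complement contains $R'$. \done

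\section{Reflecting the handlebody across $I$-bundles}

In this section we assume that $M$ has no Heegaard splitting of genus two.

Let $\KK$ and $\UU$ be the orientable twisted $I$-bundles over the Klein bottle with one hole and the projective plane with two holes. Both are handlebodies. The horizontal boundary of $\KK$ is a torus with two holes, and its vertical annulus represents $x^2y^2$ in a free basis. The horizontal boundary of $\UU$ is a sphere with four holes, and its vertical annuli represent the primitive elements $y$ and $x^2y$.

A \emph{stage} consists of a decomposition and an immersion. The decomposition is
\[
M=D\cup A\cup T_1\cup\dots\cup T_n,\qquad n\le2,
\]
into submanifolds with disjoint interiors. Here $D$ and $A$ are non-elementary and have boundary $\Sigma$. The piece $D$ is a handlebody, and so is $A$ if $n>0$. The \emph{bindings} $T_i$ are disjoint solid tori. Each $\partial T_i$ is the union of an annulus in $\partial D$ and an annulus in $\partial A$, whose core $u_i$ winds $k_i\ge3$ times around $T_i$. The rest of $\partial D$ is a connected surface $\Phi=D\cap A$.

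To describe the immersion, shrink each $T_i$ to its core $e_i$. A lift of $e_i$ to $\HH$ is then surrounded by $2k_i$ sectors, lying alternately over $D$ and $A$. We require a $\pi_1$-surjective immersion $f:C\to M$ of a handlebody with the following properties. There is one curve on $\partial C$ over each $e_i$. The rest of $\partial C$ maps homeomorphically onto the interior of $\Phi$, with $C$ on the side of $D$. Along the curve over $e_i$, the handlebody $C$ covers an odd number $a_i\le2k_i-3$ of sectors. We call $a_i$ the \emph{angle}.

Theorem~\ref{handlebody} gives a stage with $n=0$ and $C=D=V$. We may move a stage by any ambient isotopy. The \emph{inner curves} of a page $B$ of $(A,\Phi)$ are the boundary curves of $\partial_hB$ that are parallel to no $u_i$.

Suppose that $(A,\Phi)$ has a page $B$ of type $\KK$ or $\UU$, that the annuli $A\cap T_i$ are vertical annuli of $B$, and that every other vertical annulus is attached to its own solid torus, of valence at least three. Glue the double cover $\partial_hB\times I$ of $B$ to $C$ along $\partial_hB\times0$. This only adds a collar to $C$. The new immersion is adapted to the decomposition in which $B$ takes the role of $D$, and $D$ takes the role of $A$. The old angles increase by two, and the solid tori in $A$ become new bindings of angle three. We call this \emph{reflection in $B$}.

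After a reflection, call a binding \emph{closed} if its angle is $2k_i-1$. Near a closed binding, the new $\partial C$ coincides with the boundary of the old $D$. If all bindings were closed, we could glue on a copy of the old $D$ and obtain a connected covering of $M$, of degree at least two, through which $f$ factors. Since $f$ is $\pi_1$-surjective,
\begin{equation}\label{notclosed}
\text{a reflection never closes all the bindings.}
\end{equation}
If one of two bindings is closed, then $B=\UU$, and we add that solid torus to $B$. The result is still a handlebody. So a reflection always produces a new stage.

\begin{prop}\label{touch}
Let $r\ge r_0$, $k=k(r)$ and $s=k+4$. There is $r^*$ with the following property. Suppose that in some stage $D$ contains disjoint $r^*$-balls $\mathcal B_1,\dots,\mathcal B_{2s}$ that lift homeomorphically to $C$. Then $\Phi$ is $\pi_1$-injective in $A$, and $(A,\Phi)$ has a page $B$.

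Suppose also that $n\le1$ and that $B$ has an inner curve. Let $R_j$ be the $r$-ball concentric with $\mathcal B_j$. Then $D$ contains a collar $Q$ of a connected subsurface disjoint from the inner curves, such that:
\begin{enumerate}
\item[(a)] $Q$ contains an $r$-ball $R\subset\mathcal B_1\cup\dots\cup\mathcal B_s$;
\item[(b)] all but at most $k$ of the $R_j$, which we call \emph{free}, miss the frontier of $Q$, and the free ones with $j\le s$ lie outside $Q$;
\item[(c)] neither $R$ nor a free ball in $Q$ has its group carried, under the projection of $Q$ to $\partial D$, into that of a pair of pants.
\end{enumerate}
\end{prop}

\pf Let $\delta$ consist of the obstacles at the centres of $R_1,\dots,R_s$. Shrink $D$ slightly and let $Z$ be its complement, so that $f(\partial C)$ lies in the interior of $Z$. The surface $\partial D$ is incompressible in $D\sm\delta$ by (F3). It is incompressible in $Z$ by Lemma~\ref{tori}(b). In particular $\Phi$ is $\pi_1$-injective in $A$.

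The universal cover of $Z$ is a tree of copies of the universal cover of $A$ and lines over the $e_i$, with a collar attached. A lift $\Pi$ of $\partial C$ is a union of sheets of $\Phi$. By injectivity, distinct boundary lines of a sheet lie on distinct lines. At each line, $\Pi$ passes between two different copies of $A$, because $2k_i-a_i\ge3$. So $\Pi$ is an embedded plane, and $f|\partial C$ is $\pi_1$-injective in $M\sm\delta$.

Let $Y\cong\Sigma\times\RR$ be the corresponding cover. Then $\partial C$ lifts to a level surface. Let $O$ be the half of $Y$ on the side away from $C$, which we regard as the upper half. The manifold $N=C\cup O$ is an unwrapping along $\delta$, with $\gamma_0$ in a lift of $\mathcal B_1$.

Let $C^+\subset N$ be given by Proposition~\ref{enclose}. Declare $R_j$ free if it misses $p(\partial C^+)$, so that (C2) applies. The path in Proposition~\ref{enclose}(b) runs from a cusp in $O$ into $C$. It must therefore leave the ball $\mathcal B_i$ over which it starts. By (C1), $O\cap C^+$ contains a compact component $\tilde R$ of the preimage of an $r$-ball $R\subset\mathcal B_i$ that misses all the $R_j$. Let $\tilde D\subset O$ be the lift of $D\sm\delta$ that contains $\tilde R$. Its group is not cyclic.

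Since $O$ retracts to $\partial C$, this group is carried by the boundary component $\partial_0$ of $\tilde D$ that faces $\partial C$. By \eqref{nopage}, the other boundary components have cyclic or trivial groups, and no other lift of $D\sm\delta$ separates $\tilde D$ from $\partial C$. So $\pi_1\tilde D$ is the common stabilizer of $\Pi$ and a boundary plane $\Pi'$ of the universal cover of $Z$.

The planes $\Pi$ and $\Pi'$ never run along the same sheet, because $\Pi'$ is on the side away from $C$. Consider the intersection of their subtrees. It is not a star about a line, since its stabilizer is not cyclic. So it is a single copy of $A$, or it contains a copy of $A$ with two adjacent lines. In both cases two distinct sheets have a non-cyclic common stabilizer, and (F2) gives the page $B$.

Now let $n\le1$, and suppose $B$ has an inner curve. We claim that $\pi_1\tilde D=\pi_1\Psi$ for a subsurface $\Psi\subset\partial D$ disjoint from the inner curves. For $n=0$ this is (F2). For $n=1$, some component of $A\sm B$ has valence one, and it contains $u_1$ because $\Phi$ is incompressible. So $A\cap T_1$ is a vertical annulus of $B$, and the other components have valence at least three. The two planes lie on opposite sides of a lift of $B$. They part at each inner curve. They part at each line over $e_1$ unless $2k_1-a_1=3$, in which case they continue on opposite sides of the next lift of $B$. So $\Psi$ is a component of $\partial_hB$, or of its union with the annulus around $u_1$.

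Lift $\partial C^+$ to a level surface of $Y$. The chain bounded by $\partial C^+-\partial C$ has degree one at $\tilde R$ in $N$. The other preimages of $\tilde R$ in $Y$ lie in the lower half, where the lifted chain has degree at most zero. Hence $\tilde R$ lies in the product region between $\partial C^+$ and a very low level.

Remove the trivial circles in which $\partial C^+$ meets the lifts of $\partial D$ in $O$, by an isotopy that misses all lifts of $R$ and of the free balls. Cut the product region along these lifts of $\partial D$. By (F1), the piece $Q\subset\tilde D$ containing $\tilde R$ is a product $S\times I$ with $S\subset\partial\tilde D$. As $\pi_1S$ is not cyclic, $S$ lies in $\partial_0$, and we isotope it into the core $\Psi$ of $\partial_0$. Push the rest of $\partial Q$ into the interior of $\tilde D$.

Being compact, $Q$ contains no lift of a free ball with $j\le s$. Let $R'$ be one such ball. Apply Lemma~\ref{norm} to the frontier of $Q$, completed by $\partial D\sm S$. It shows that $Q$ has degree one over $R$, and degree at most one over every free ball. Remove these balls from $Q$ and from $D\sm\delta$, and apply Lemma~\ref{overlap}.

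By (F1), an incompressible annulus with boundary on the frontier of $Q$ is parallel to the frontier across a solid torus, and that solid torus contains none of the balls. An annulus that compresses in $Q$, but not in the complement of the balls, cuts off a piece with trivial image, which we discard as in Step 3 above. Here we may choose the product $Q$ with this done in advance, since an essential curve of its frontier is nontrivial in $Q$ and no such annulus then exists. By the annulus theorem there are no essential singular annuli. So $Q$ embeds in $D$, which proves (a) and (b). Part (c) is Lemma~\ref{pants}, applied to the cover of $M\sm\delta$ belonging to $\partial D$. \done

An \emph{$(m,r)$-stack} over a subsurface $S\subset\Phi$ is a collar $\partial D\times[0,m]\subset D$ together with an $r$-ball in each $S\times(j-1,j)$. Since $f$ is a covering over the interior of $D$, these balls lift homeomorphically to $C$. Pushing $S$ across $S\times[0,m]$ is an isotopy that moves the stack into $A$. So if we reflect in a page whose horizontal boundary contains $S$, the new stage again has an $(m,r)$-stack over $S$.

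\begin{lem}\label{two}
There is no stage with $n=2$ and $D=\UU$ that has an $(m,r)$-stack with $m$ and $r$ large.
\end{lem}

\pf By Proposition~\ref{touch}, $(A,\Phi)$ has a page $B$. As $\Phi$ is planar, $B$ is $\UU$ or the product over a pair of pants. Some component of $A\sm B$ has valence one, and it contains one of the $u_i$, say $u_1$. Then $u_2$ lies on another component $J$. It winds once around $J$. Otherwise $J\cup T_2$ would not be a solid torus, so $u_2$ would be trivial in $\Gamma$ by Lemma~\ref{tori}(a), and $D$ would be elementary.

If $B=\UU$, it follows that $A=B$. If $B$ is a product, then $\pi_1B$ is free on $u_2$ and the third boundary curve $w$. We obtain $\pi_1A$ by adjoining a root of $w$, or a letter conjugating $u_2$ to $w^{\pm1}$. In all cases $u_2$ is primitive in $\pi_1A$. So $A\cup T_2$ and $D\cup T_1$ are handlebodies, and $M$ has a splitting of genus two. \done

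\begin{lem}\label{stack}
For every $r\ge r_0$ there are $m$ and $r^*$ with the following property. Suppose a stage with $n=1$ has an $(m,r^*)$-stack over $S$, and that the boundary curves of $S$ are non-separating in $\partial D$ and not primitive in $D$. Suppose the page of $(A,\Phi)$ has an inner curve. Then a ball of the stack contains an $r$-ball that lies in a collar $Q_0\subset\partial D\times[0,m)$ of a subsurface disjoint from the inner curves. Moreover, if $S$ is cut along the inner curves in minimal position, some piece has negative Euler characteristic and is not a pair of pants.
\end{lem}

\pf Take $k$, $s$ and $r^*$ from Proposition~\ref{touch}, and let $m=(2s)^2$. Project the group of each concentric $r$-ball to $\pi_1\partial D$ along the stack. The image is not cyclic, so it lies in at most one torus with one hole, which we call its \emph{label}. We can select $2s$ balls such that all have the same label, or no two share a label. Number them by increasing depth and apply Proposition~\ref{touch}.

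Let $L$ be a level surface of the stack that misses the balls, and suppose a free ball $R'$ outside $Q$ lies deeper than $L$. Then $L$ is $\pi_1$-injective in $D\sm R'$ by (F3). The frontier of $Q$ is incompressible in $D\sm(R\cup R')$ by Lemma~\ref{norm}. So we can remove their trivial circles of intersection by an isotopy that misses $R$ and the free balls, and then apply (F1) to $L\cap Q$. Let $Q_0$ be the piece of $Q\sm L$ that meets $\partial D$.

\emph{No free ball $R_j$ with $j>s$ lies in $Q$.} Suppose one does. Choose free balls $R_a,R_b,R_c$ with $a<b<c\le s$, and take $L$ between $R_b$ and $R_c$. Then $R_j$ lies beyond a component $\Theta$ of $L\cap\partial Q_0$, which carries its group. The piece $Q_0$ contains a product $\Theta\times I$ that runs from $\partial D$ to $L$ and misses $R_a$ and $R_b$. So the groups of these two balls lie in the complement of $\Theta$. By Proposition~\ref{touch}(c), $\Theta$ is not a pair of pants. It is therefore a torus with one hole, and its complement $\Theta'$ is the label of both $R_a$ and $R_b$. By our selection, $\Theta'$ is also the label of $R_j$.

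The surfaces $\Theta$ and $\Theta'$ are non-elementary, hence incompressible in $D$. The group of $R_j$ stabilizes a sheet of each. By (F2) and Proposition~\ref{touch}(c), the page of $(D,\Theta\cup\Theta')$ is all of $\Theta\times I$. Since $D$ is a handlebody, $D=\Theta\times I$. So every non-separating curve disjoint from $\partial\Theta$ is primitive. But $S$ and $\Theta'$ share a non-cyclic subgroup, so $S$ contains $\partial\Theta$ up to isotopy. Then $\partial S$ is disjoint from $\partial\Theta$, contrary to the hypothesis. This proves the claim.

Thus some free $R_j$ with $j>s$ lies outside $Q$. Take $L$ between $\mathcal B_s$ and $\mathcal B_{s+1}$, and let $D'$ be the handlebody inside $L$. The ball $R$ lies outside $D'$. If it were not in $Q_0$, it would lie beyond two nested components of $L\cap Q$. The second of these would have a non-cyclic group and be homotopic into the first within $D'\sm R_j$. They are disjoint subsurfaces of $L$, so $(D'\sm R_j,L)$ would have a page, contrary to \eqref{nopage}. So $R\subset Q_0$.

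The projections of $\pi_1R$ along $Q_0$ and along the stack now agree. This group lies in $S$ and misses the inner curves, so the last statement follows from Proposition~\ref{touch}(c). \done

\section{The splitting of genus two}

\noindent{\bf Proof of Theorem \ref{main}:}
Suppose that $M$ has no splitting of genus two. We apply the results of Section~5 finitely many times. The radius and the length of stack required at each application depend only on what the later applications require. We choose these constants in reverse order, and Theorem~\ref{handlebody} then determines $v_0$. We call a stack \emph{large} if it is long enough, and has large enough balls, for the steps that remain.

\medskip
\emph{Stage 1.} Start with $D=C=V$ and $A=M\sm V$. Proposition~\ref{touch} gives a page $B$. Its base is not a closed surface. If it were, it would be a mod $2$ cycle disjoint from $V$. A fibre of $B$, closed up through $V$, meets this cycle once, so $V$ would not be $\pi_1$-surjective.

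So $B$ has inner curves. By parts (a) and (c) of the proposition, $B$ is non-elementary and its base is not a pair of pants. The base is therefore a torus or Klein bottle with one hole, or a projective plane with two holes. In each case a boundary curve that is trivial in $\Gamma$ would make $B$ elementary. By Lemma~\ref{tori}(a) the components of $A\sm B$ are thus solid tori, and by (F2) their valences are at least three.

Extend the base of $B$ to the cores of these solid tori. If it is a torus with one hole, we get a cycle modulo the valence. If $B=\UU$ and both annuli lie on one solid torus, we get a cycle mod $2$. Both contradict surjectivity as before. So $B$ is $\KK$ or $\UU$, and we can reflect in it.

Before doing so we build a stack. Remove from $V$ the collar $Q$ and a thin collar of the rest of $\partial V$. What remains is isotopic to $V$ and still contains a free ball, so we can repeat the argument inside that ball with a smaller radius. Iterating gives a large stack over $\partial_hB$. Now reflect. Lemma~\ref{two} rules out $B=\UU$.

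\medskip
\emph{Stage 2.} We have $D=\KK$, $A=V$, and one binding $T_c$, with curve $c$, winding number $k_c$ and angle three. There is a large stack over $\Phi=\partial\KK\sm c$, so $(V,\Phi)$ has a page. If this page has no inner curve, then $V$ is itself a bundle of type $\KK$ with vertical annulus around $c$. We could then reflect back and forth until the binding closes, contrary to \eqref{notclosed}.

So Lemma~\ref{stack} applies, since $c=x^2y^2$ is not primitive. It shows that the page is not the product over a pair of pants. Hence $V=\UU\cup T_u$, where the inner curve $u$ winds $k_u\ge3$ times around $T_u$. Put $S=\partial_h\UU$, the sphere with four holes complementary to $c\cup u$.

Divide the stack into blocks and apply Lemma~\ref{stack} to each block, after an isotopy of the stage that makes this block the outermost one. Each block then contains a ball that misses a vertical annulus over $c$. Since the ball lies in $Q_0$, it also misses a vertical annulus over $u$. The two annuli meet in trivial circles only, and these can be removed without crossing the ball. So we obtain a large stack over $S$. It persists through all the reflections below.

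Reflect in $\UU$. The angle at $c$ becomes five and the angle at $u$ is three. If $k_c>3$ this contradicts Lemma~\ref{two}. So $k_c=3$, and $T_c$ is closed. The remaining stages are listed in Table~\ref{stages}.

\begin{table}[ht]
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
Stage & $D$ & $A$ & Angle at $c$ & Angle at $u$\\
\hline
2 & $\KK$ & $\UU\cup T_u$ & 3 & --\\
3 & $\UU\cup T_c$ & $\KK$ & -- & 3\\
4 & $\KK$ & $\UU\cup T_c$ & -- & 5\\
5, if $k_u\ge5$ & $\UU$ & $\KK$ & 3 & 7\\
5, if $k_u=4$ & $\UU\cup T_u$ & $\KK$ & 3 & --\\
\hline
\end{tabular}
\end{center}
\vspace{.1in}
\caption{The stages when $k_c=3$}
\label{stages}
\end{table}

\emph{Stage 3.} Here $D=\UU\cup T_c$, $A=\KK$ and $\Phi=\partial\KK\sm u$. In a free basis of $\pi_1D$ we have $c=y^3$ and $u=x^2y^3$, and neither is primitive. By Proposition~\ref{touch}, $(\KK,\Phi)$ has a page. Suppose it has an inner curve. Every proper subsurface of $S$ with negative Euler characteristic is a pair of pants. So by Lemma~\ref{stack}, no inner curve cuts $S$, and the only inner curve is $c$. Then $c$ winds at least three times around a solid torus in $\KK$. This is impossible, as $x^2y^2$ is not a proper power.

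So $\KK$ has a second structure of type $\KK$, with vertical annulus around $u$. Reflect in it. The angle at $u$ becomes five, and \eqref{notclosed} gives $k_u\ge4$.

\medskip
\emph{Stages 4 and 5.} Now $A=\UU\cup T_c$, and we reflect in $\UU$. The angle at $u$ becomes seven, and $T_c$ is again a binding of angle three. If $k_u\ge5$ this contradicts Lemma~\ref{two}. If $k_u=4$, then $T_u$ is closed. The new stage has $A=\KK$ and the single binding $T_c$. Reflection in the original structure of $\KK$ raises its angle to $5=2k_c-1$, contrary to \eqref{notclosed}.

Every case leads to a contradiction, so $M$ has a splitting of genus two. Its genus is not smaller, because $\Gamma$ is not cyclic. \done

\section{Conclusions}

By the theorem of J\o rgensen and Thurston, the closed hyperbolic 3-manifolds of volume at most $v_0$ arise from finitely many manifolds by Dehn filling. So Theorem~\ref{main} has the following consequence.

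\begin{cor}
There is a finite set of finite-volume hyperbolic 3-manifolds such that every counterexample to Question~\ref{q} is one of them or a Dehn filling of one of them. Every other two-generator closed orientable hyperbolic 3-manifold has a presentation with two generators and two relators that comes from a Heegaard splitting.
\end{cor}

Only finitely many of these fillings have injectivity radius at least $\epsilon$, so this contains Agol's theorem.

The proof changes the generating pair, and we do not claim that a given pair comes from a splitting. Closed hyperbolic 3-manifolds can have arbitrarily many Nielsen classes of generating pairs \cite{hw}. We have not computed $v_0$. The method needs large balls on both sides of a surface of genus two, so it says nothing about manifolds of small volume. For manifolds of volume at most $v_0$, Question~\ref{q} remains open.

\end{document}
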